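\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem,booktabs,tabularx}
\usepackage[most]{tcolorbox}
\usepackage[hidelinks]{hyperref}

\newtcolorbox{notebox}[1]{breakable,colback=blue!4,colframe=blue!35!black,
  boxrule=0.6pt,fonttitle=\bfseries,title={#1}}
\newtcolorbox{checkbox}[1]{breakable,colback=yellow!8,colframe=orange!55!black,
  boxrule=0.6pt,fonttitle=\bfseries,title={Check: #1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\lev}{lev}
\newcommand{\FF}{\mathbb F}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
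\newcommand{\OO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\bj}{\mathbf j}
\newcommand{\bp}{\mathbf p}
\newcommand{\Lh}{L_{\mathrm h}}
\newcommand{\Lhb}{\overline L_{\mathrm h}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}

\title{A polynomial gap between homogeneous and general arithmetic formulas
over every field, including the border model over $\CC$\\[6pt]
\large Proof by a top Chern class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that homogeneous arithmetic formulas are polynomially weaker than
general formulas, with no restriction on depth and no multilinearity
assumption. Over every field, we give explicit homogeneous polynomials $F$ of
degree $d=s^{o(1)}$ whose formula size $L$ and homogeneous formula size $\Lh$
satisfy
\[
  L(F)\le s,\qquad \Lh(F)\ge s^{3/2-o(1)},\qquad
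  \Lh(F)\ge d^{\,\Omega(\log\log d)}\,L(F).
\]
Over $\CC$ the lower bounds also hold for limits of homogeneous formulas.
Circuits can be homogenized at the cost of a factor polynomial in the degree.
Our result shows that formulas cannot. Whether the gap can be superpolynomial
in $s$ remains open.

Fournier, Limaye, Srinivasan and Tavenas separated the two models when the
variables carry unequal weights. We pass to the ordinary grading by replacing
each weighted variable with a form in many variables of degree one. The ways in
which a formula can disregard the intended weights are then sections of
nontrivial line bundles on an affine bundle over projective space. A nonzero top
Chern class gives a common zero of these sections, and a rank count at that
point gives the lower bound.
\end{abstract}

\noindent\textbf{Keywords:} arithmetic formulas, homogenization, lower bounds,
border complexity, Chern classes, Borsuk--Ulam theorem.

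\begin{notebox}{Layout}
Sections~\ref{sec:intro} and~\ref{sec:guide} state the results and describe the
argument informally. Sections~\ref{sec:setup}--\ref{sec:combine} contain the full
proof. Shaded boxes are commentary, and no proof depends on them.
\end{notebox}

\section{Introduction}\label{sec:intro}

\subsection{The problem and the result}

An \emph{arithmetic formula} over a field $\FF$ is a rooted binary tree whose
leaves are variables or constants and whose other nodes are sums or products.
Its \emph{size} is the number of leaves labelled by variables. It is
\emph{homogeneous} if every node computes a homogeneous polynomial. For a form
$f$, let $L(f)$ be the least size of a formula for $f$, and let $\Lh(f)$ be the
least size of a homogeneous one. Over $\CC$, let $\Lhb(f)$ be the least $S$ such
that $f$ is a coefficientwise limit of forms $g$ of the same degree with
$\Lh(g)\le S$.

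A circuit of size $s$ for a form of degree $d$ can be turned into a homogeneous
circuit of size $O(sd^2)$~\cite{Str73}. That construction reuses gates, so it
does not apply to formulas. The cost of homogeneity for formulas has been
studied since the work of Nisan and Wigderson~\cite{NW97,HY11,Raz13,FLST24}. To
our knowledge, even the possibility $\Lh(f)\le d^{O(1)}L(f)$ had not been
excluded. We exclude it.

Fix integers $m$ and $k$, and derived parameters, as follows:
\begin{equation}\label{eq:params}
  m\ge8,\qquad \ell=m2^{m-1},\qquad k\ge2^{\ell^2},\qquad
  W=k^{2m-2},\qquad D=\frac{\ell(k+1)}2 .
\end{equation}
Put $w_j=(\ell+1)j$. The variables are $x_i$, $u_{a,j,i}$ and $y_{a,j,i}$, for
$a\in[\ell]$, $j\in[k]$ and $i\in[W]$. All of them have degree one. Define the
\emph{selectors} and the \emph{gadgets}
\[
  Y_{a,j}=\sum_{i=1}^W y_{a,j,i},\qquad
  U_{a,j}=\sum_{i=1}^W u_{a,j,i}\,x_i^{\,w_j-1}.
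\]
With $\cJ=\{\bj\in[k]^\ell: j_1+\dots+j_\ell=D\}$, our polynomial is
\begin{equation}\label{eq:F}
  F=F_{m,k}=\sum_{\bj\in\cJ}\ \prod_{a=1}^{\ell}Y_{a,j_a}U_{a,j_a}.
\end{equation}
Its coefficients are $0$ and $1$. It is homogeneous of degree
$d=(\ell+1)D+\ell$, and $k\le d\le k^2$ by Lemma~\ref{lem:numbers} below.

\begin{theorem}[Main theorem: exact model]\label{thm:main}
Over every field,
\[
  k^{2m-2}\le L(F)\le k^{2m+2},\qquad
  k^{3m-4}\le \Lh(F)\le k^{3m+\log_2m}.
\]
The formula of size at most $k^{2m+2}$ has constant depth when unbounded fan-in
is allowed.
\end{theorem}

\begin{theorem}[Main theorem: border model]\label{thm:border}
Over $\CC$, we have $\Lhb(F)\ge k^{3m-4}$.
\end{theorem}

Thus $\log\Lh(F)/\log L(F)$ tends to $3/2$ as $m\to\infty$.

\begin{corollary}[The cost of homogenization]\label{cor:cost}
The following statements hold over every field.
\begin{enumerate}[label=(\roman*)]
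\item For all constants $c,\varepsilon>0$ there is a form $f$ with
$\Lh(f)>c\,(\deg f)^{c}\,L(f)^{3/2-\varepsilon}$.
\item Take $k=2^{\ell^2}$ and $s=k^{2m+2}$, and let $m\to\infty$. Then
$L(F)\le s$, $d=s^{o(1)}$, and
\[
  \Lh(F)\ge s^{3/2-O(1/\log\log s)},\qquad
  \Lh(F)\ge d^{\,\Omega(\log\log d)}\,L(F).
\]
\end{enumerate}
Over $\CC$, both statements hold with $\Lhb$ in place of $\Lh$.
\end{corollary}

\subsection{The argument in one chain of inequalities}

Suppose that $F$ has a homogeneous formula of size $S<k^{3m-4}$. We construct a
substitution $\tau$, depending on the formula, that sends $Y_{a,j}$ to a single
variable $y_{a,j}$ and $U_{a,j}$ to a single variable $z_{a,j}$. Let $M(\tau F)$
be the matrix of coefficients of $\tau F$, with rows indexed by monomials in $y$
and columns by monomials in $z$. We show that
\begin{equation}\label{eq:chain}
  \frac{k^{\ell-1}}{\ell}\ \le\ \rank M(\tau F)\ \le\
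  \underbrace{\frac{5S}{W}\,(m+1)^\ell k^{\ell-m}}_{\text{part that obeys the weights}}
  +\underbrace{\frac{4S}{W}\,2^\ell k^{\ell-m}}_{\text{remainder}}
  \ <\ \frac{k^{\ell-1}}{\ell},
\end{equation}
which is impossible.

\begin{notebox}{Roadmap: the four steps behind \eqref{eq:chain}}
\begin{enumerate}[leftmargin=1.8em,itemsep=2pt]
\item \textbf{Shrink the formula.} Keep one variable from each selector. The
formula collapses to a tree with $O(S/W)$ leaves, each of which is a selector
variable or a form in $x,u$ (Lemma~\ref{lem:skeleton}).
\item \textbf{Impose the weights.} Choose $\tau$ so that all these forms become
weighted homogeneous in $z$, up to terms of degree at least $m$
(Theorem~\ref{thm:lift}).
\item \textbf{Bound the two parts.} The weighted homogeneous part has few
nonzero columns, and the remainder has small rank (Lemmas~\ref{lem:columns}
and~\ref{lem:tail}).
\item \textbf{Evaluate the target.} For every permitted $\tau$, the matrix
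$M(\tau F)$ is diagonal of rank $|\cJ|$ (Proposition~\ref{prop:target}).
\end{enumerate}
\end{notebox}

\subsection{Why a weighted lower bound is not enough}

Give $z_{a,j}$ the weight $w_j$. A formula for
$\sum_{\bj\in\cJ}\prod_az_{a,j_a}$ in which every node is \emph{weighted}
homogeneous must keep track of partial sums of the $j_a$, and this makes it
large~\cite{FLST24}. The argument uses the fact that a variable cannot be split
between two factors.

A form of degree $w_j$ can be split. After $z_{a,j}$ is replaced by such a form,
a formula may distribute that form over several factors and give those factors
degrees unrelated to $\bj$. The main task is to find a restriction that removes
such splittings and keeps the target intact.

\subsection{The lifting theorem}

The next statement provides the restriction. It does not mention formulas.

\begin{theorem}[Lifting of weights]\label{thm:lift}
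Let $\FF$ be algebraically closed, let $W\ge2$ and $n\ge1$ be any integers, and
let $z_1,\dots,z_n$ be variables with integer weights
$\omega_1,\dots,\omega_n\ge2$. Put
$U_b=\sum_{i=1}^Wu_{b,i}x_i^{\omega_b-1}$. Let $P_1,\dots,P_R\in\FF[x,u]$ be
homogeneous of degrees $\delta_1,\dots,\delta_R$, and let $\cM$ be a finite set of
monomials in $z$. If $R\,|\cM|<W$, then there are scalars $\xi_i,\nu_{b,i}$ such
that the substitution
\[
  \sigma:\quad x_i\mapsto\xi_i,\qquad u_{b,i}\mapsto\nu_{b,i}z_b
\]
has the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\sigma(U_b)=z_b$ for every $b$.
\item If $\mu\in\cM$ and $\wt\mu\ne\delta_r$, then $\mu$ has coefficient zero in
$\sigma(P_r)$.
\end{enumerate}
If $\FF=\CC$, one can also require $|\xi_i|\le1$ and
$|\nu_{b,i}|\le W^{\omega_b}$.
\end{theorem}

\begin{notebox}{The useful feature of Theorem~\ref{thm:lift}}
The width $W$ has to exceed only the \emph{number} of conditions. The degrees
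and the complexity of the forms $P_r$ play no role. For this reason the gap in
Theorem~\ref{thm:main} is a power of the formula size.
\end{notebox}

\subsection{Context and earlier work}

Separations between homogeneous and general formulas were known under additional
restrictions. For depth three, one follows from the lower bound of Nisan and
Wigderson for elementary symmetric polynomials~\cite{NW97} and Ben-Or's
interpolation formula (see~\cite{SW01}). Hrube\v s and Yehudayoff~\cite{HY11}
obtained a superpolynomial separation for multilinear formulas. In the other
direction, Raz~\cite{Raz13} showed that formulas of size $s$ can be homogenized
at polynomial cost when $d=O(\log s)$. Conversions of this kind are the first
step in lower bounds such as~\cite{LST21}.

The closest earlier work is that of Fournier, Limaye, Srinivasan and
Tavenas~\cite{FLST24}. They proved a superpolynomial lower bound for weighted
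homogeneous formulas of any depth. The weighted polynomial underlying
\eqref{eq:F} is theirs. So is the idea of counting the monomials that are
compatible with a fixed sequence of degrees, which Lemma~\ref{lem:columns}
adapts. Our contribution is the transfer to the ordinary grading. It consists of
Theorem~\ref{thm:lift} and of the selector construction that makes the number of
conditions small enough to apply it.

Several other ingredients are borrowed. Lemma~\ref{lem:skeleton} is a graded
version of the contraction used by Nechiporuk~\cite{Nec66} and
Kalorkoti~\cite{Kal85}. Ranks of coefficient matrices were used by
Nisan~\cite{Nis91}. Kumar~\cite{Kum19} and Chatterjee, Kumar, She and
Volk~\cite{CKSV22} prove lower bounds by passing to a common zero of
intermediate polynomials. Over $\CC$, our common-zero lemma is an instance of the
Borsuk--Ulam theorem for circle actions~\cite{FH88}. An early use of a
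Borsuk--Ulam argument against short algebraic identities is~\cite{DLP80}.

The superpolynomial circuit lower bounds announced by Anthropic and OpenAI in
November 2026 (see the account in~\cite{Raz26}) address a different comparison.
Here the hard polynomial must itself have a small formula. We do not use those
results.

\subsection{Reading guide}

Section~\ref{sec:guide} explains the design of $F$. Section~\ref{sec:setup} fixes
definitions and proves the common-zero lemma, from which
Section~\ref{sec:lift} derives Theorem~\ref{thm:lift}. A reader who accepts that
theorem needs only linear algebra and counting for the rest.
Sections~\ref{sec:skeleton} and~\ref{sec:rank} treat the formula,
Section~\ref{sec:target} treats the target, and Section~\ref{sec:combine}
compares the two.

\section{An informal guide for complexity theorists}\label{sec:guide}

\subsection{Why the gadgets must be wide}

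If we took $W=1$, every term of \eqref{eq:F} would contain the same power of
$x_1$. After this power is factored out, all gadgets have degree one and the
interpolation formula for $F$ is homogeneous. So a narrow gadget gives no
separation. In a wide gadget the degree is carried by any one of $W$ different
variables, and a formula cannot cheaply treat them all in this way.

\subsection{A degree mismatch is a twist}

Consider one gadget $U=\sum_iu_ix_i^{\omega-1}$. The substitution $x=\xi$,
$u=z\nu$ turns it into $z$ exactly when
\[
  \sum_i\nu_i\xi_i^{\omega-1}=1 .
\]
Geometrically, $(x,u)=(\xi,0)$ is a smooth point of the hypersurface $U=0$, and
$\nu$ is a direction on which the differential of $U$ takes the value one. The
condition is preserved by the scaling
$(\xi,\nu)\mapsto(\lambda\xi,\lambda^{1-\omega}\nu)$.

Now let $P$ be any form of degree $\delta$. Under this scaling, the coefficient
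of $z^t$ in $P(\xi,z\nu)$ is multiplied by $\lambda^{\delta-t\omega}$. The
coefficients that we want to remove are therefore the ones with a nonzero
exponent, or \emph{twist}. Fewer than $W$ functions with nonzero twists always
have a common zero. This extends the familiar fact that fewer than $W$ forms of
positive degree have a common zero in $\PP^{W-1}$.

\subsection{A worked example: one gadget}

Suppose that $U=\sum_{r=1}^RP_rQ_r$, where all factors are forms of degree
strictly between $0$ and $\omega$. If $4R<W$, apply Theorem~\ref{thm:lift} to the
$2R$ factors, with $\cM=\{1,z\}$. Neither monomial has the weight of any factor,
so every factor becomes a multiple of $z^2$. Then $z=\sigma(U)$ is a multiple of
$z^4$, which is absurd. Splitting the gadget thus takes at least $W/4$ products.
This special case also follows from a standard singular-locus argument.
Theorem~\ref{thm:lift} handles many gadgets at once, including forms that mix
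their variables.

\subsection{Why the selectors are present}

A formula for $F$ has more than $W$ nodes, so we cannot impose a condition at
every node. Restricting to one variable of each selector leaves a tree with only
$O(S/W)$ leaves. The price is that a leaf may now be a complicated form, such as
a product of many gadgets. Such a leaf contains no selector variable, however,
while $F$ pairs each gadget with its own selector. The leaf therefore contributes
little to the rank between selectors and gadgets.

\subsection{Dictionary}

\begin{center}\small
\begin{tabularx}{\textwidth}{@{}lXX@{}}
\toprule
Object & Meaning & Purpose\\
\midrule
$U_{a,j}$ & Wide form of degree $w_j$ & Stands for a variable of weight $w_j$\\
$Y_{a,j}$ & Sum of $W$ variables & Divides the number of relevant leaves by $W$\\
Skeleton & The formula after contraction & Has few forms in $x,u$ at its leaves\\
Twist & Degree of a form minus weight of a monomial & Nonzero twists can be made to vanish\\
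$M(g)$ & Coefficient matrix between $y$ and $z$ & Its rank is compared on the two sides\\
\bottomrule
\end{tabularx}
\end{center}

\section{Formal setup and basic facts}\label{sec:setup}

\subsection{Graded formulas}

Suppose that the variables have positive integer weights. We regard the zero
polynomial as homogeneous of every weight.

\begin{definition}\label{def:graded}
A \emph{graded formula} is a binary tree of sums and products, with arbitrary
polynomials at the leaves, together with an integer $\deg v\ge0$ for every node
$v$, such that:
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item the label of a leaf $v$ is weighted homogeneous of weight $\deg v$;
\item a sum node has the same degree as each of its children;
\item the degree of a product node is the sum of the degrees of its children.
\end{enumerate}
\end{definition}

By induction, every monomial occurring at a node $v$ has weight $\deg v$.
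Replacing the label of a leaf by zero keeps the formula graded.

\begin{lemma}\label{lem:graded}
Give all variables weight one. If $g\ne0$ has a homogeneous formula of size $S$,
then it has a graded formula whose leaves are variables and constants, with at
most $S$ variable leaves.
\end{lemma}

\begin{proof}
Use induction on the nodes that compute nonzero polynomials, and assign to each
the degree of its polynomial. Both children of such a product node are nonzero.
If a sum node has a zero child, replace the node by its other child. Otherwise
its children are nonzero forms whose sum is a nonzero form, so all three degrees
agree.
\end{proof}

\subsection{Admissible substitutions and the coefficient matrix}

Introduce variables $y_{a,j}$ of weight $1$ and $z_{a,j}$ of weight $w_j$, for
$a\in[\ell]$ and $j\in[k]$. The term \emph{$z$-degree} always means the ordinary,
unweighted degree in the $z$-variables. For $\bp,\bj\in[k]^\ell$ write
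$y_\bp=\prod_ay_{a,p_a}$ and $z_\bj=\prod_az_{a,j_a}$.

\begin{definition}
For $g\in\FF[y,z]$, let $M(g)$ be the $k^\ell\times k^\ell$ matrix whose
$(\bp,\bj)$ entry is the coefficient of $y_\bp z_\bj$ in $g$.
\end{definition}

\begin{definition}\label{def:admissible}
An \emph{admissible substitution} $\tau$ is given by an index $i_0\in[W]$ and
scalars $\xi_i,\nu_{a,j,i}$ satisfying $\sum_i\nu_{a,j,i}\,\xi_i^{w_j-1}=1$ for all
$a,j$. It acts by
\[
  x_i\mapsto\xi_i,\qquad u_{a,j,i}\mapsto\nu_{a,j,i}z_{a,j},\qquad
  y_{a,j,i_0}\mapsto y_{a,j},\qquad y_{a,j,i}\mapsto0\quad(i\ne i_0).
\]
Over $\CC$ we call $\tau$ \emph{bounded} if $|\xi_i|\le1$ and
$|\nu_{a,j,i}|\le W^{w_j}$ for all indices.
\end{definition}

The bounded admissible substitutions form a compact set.

\subsection{The common-zero lemma}

We use the following standard facts. Here $A^*$ is the Chow ring, with integer
coefficients, of a smooth variety over an algebraically closed field. In
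particular $A^*(\PP^{W-1})=\ZZ[h]/(h^W)$, where $h$ is the hyperplane class.
\begin{enumerate}[label=(F\arabic*),leftmargin=3em]
\item\label{f:proj} Let $\mathcal E$ be a vector bundle of rank $\rho+1$ on $B$, let
$P(\mathcal E)$ be its bundle of lines, and put
$\zeta=c_1(\OO_{P(\mathcal E)}(1))$. Then $A^*(P(\mathcal E))$ is a free
$A^*(B)$-module with basis $1,\zeta,\dots,\zeta^\rho$
\cite[Theorem~3.3]{Ful98}.
\item\label{f:exc} The Chow group of the complement of a closed subvariety is the
quotient of the ambient Chow group by the image of the Chow group of that
subvariety \cite[Proposition~1.8]{Ful98}.
\item\label{f:whit} If a direct sum of line bundles has a nowhere vanishing
section, then the product of their first Chern classes is zero. This follows
from the Whitney formula. It holds in the Chow ring for algebraic sections
\cite[Theorem~3.2]{Ful98}, and in integral cohomology for continuous sections of
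complex bundles \cite[\S14]{MS74}.
\end{enumerate}

Fix $W\ge2$, $n\ge1$ and $\omega_1,\dots,\omega_n\ge2$, and define
\[
  X=\Big\{(\xi,\nu_1,\dots,\nu_n)\in(\FF^W)^{n+1}:
  \sum_{i=1}^W\nu_{b,i}\,\xi_i^{\omega_b-1}=1\text{ for all }b\Big\}.
\]
We say that a polynomial $\phi(\xi,\nu)$ has \emph{twist} $q\in\ZZ$ if
\begin{equation}\label{eq:twist}
  \phi(\lambda\xi,\lambda^{1-\omega_1}\nu_1,\dots,\lambda^{1-\omega_n}\nu_n)
  =\lambda^q\phi(\xi,\nu)\qquad\text{for all }\lambda\ne0 .
\end{equation}

\begin{lemma}[Common zeros]\label{lem:zeros}
Let $\FF$ be algebraically closed. Let $\phi_1,\dots,\phi_E$ have nonzero twists
$q_1,\dots,q_E$, of either sign. If $E<W$, then they have a common zero on $X$. If
$\FF=\CC$, there is such a zero with $|\xi_i|\le1$ and
$|\nu_{b,i}|\le W^{\omega_b}$.
\end{lemma}

\begin{proof}
\emph{The case $\FF=\CC$.} For $\xi$ on the unit sphere of $\CC^W$, put
\[
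  \nu_{b,i}(\xi)=\frac{\overline{\xi_i}^{\,\omega_b-1}}
  {\sum_{i'}|\xi_{i'}|^{2(\omega_b-1)}} .
\]
Some coordinate has $|\xi_{i'}|^2\ge1/W$, so the denominator is at least
$W^{1-\omega_b}$. Hence $\nu(\xi)$ is continuous, the point $(\xi,\nu(\xi))$ lies
on $X$, and the required bounds hold. For $|\lambda|=1$ we have
$\nu_b(\lambda\xi)=\lambda^{1-\omega_b}\nu_b(\xi)$. By \eqref{eq:twist}, the
function $\xi\mapsto\phi_r(\xi,\nu(\xi))$ is therefore a continuous section of
$\OO(q_r)$ on $\CC\PP^{W-1}$. If these sections had no common zero, then
\ref{f:whit} would give $q_1\cdots q_E\,h^E=0$ in
$H^*(\CC\PP^{W-1};\ZZ)=\ZZ[h]/(h^W)$. This is false, because $E<W$.

\smallskip
\emph{The general case.} On $B=\PP^{W-1}$ consider the bundle map
\[
  \bigoplus_{b=1}^n\OO(1-\omega_b)^{\oplus W}\longrightarrow\OO^{\oplus n},
  \qquad
  (\nu_b)_b\longmapsto\Big(\sum_i\nu_{b,i}\,\xi_i^{\omega_b-1}\Big)_b .
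\]
It is surjective, since $\xi\ne0$. Let $\mathcal K$ be its kernel, of rank
$\rho=n(W-1)\ge1$. Let $\mathcal E$ be the preimage of the trivial line subbundle
spanned by $(1,\dots,1)$. We obtain an exact sequence
$0\to\mathcal K\to\mathcal E\to\OO\to0$. Put
\[
  Z=P(\mathcal E)\smallsetminus P(\mathcal K),\qquad \pi:Z\to B .
\]
A line in $\mathcal E$ that is not contained in $\mathcal K$ has exactly one
vector mapping to $(1,\dots,1)$. So $Z$ is the quotient of $X$ by the scaling in
\eqref{eq:twist}, and $\phi_r$ is a section of $\pi^*\OO(q_r)$.

We claim that $\pi^*:A^*(B)\to A^*(Z)$ is an isomorphism. The divisor
$P(\mathcal K)$ is the zero scheme of the composite
$\OO_{P(\mathcal E)}(-1)\to\mathcal E\to\OO$, so its class is $\zeta$. By
\ref{f:proj}, its Chow group is generated over $A^*(B)$ by the restrictions of
$1,\dots,\zeta^{\rho-1}$. By the projection formula, its image in
$A^*(P(\mathcal E))$ is the $A^*(B)$-span of $\zeta,\dots,\zeta^\rho$. The claim
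now follows from \ref{f:proj} and \ref{f:exc}.

Consequently $\pi^*(q_1\cdots q_E\,h^E)\ne0$. By \ref{f:whit}, the sections
$\phi_r$ have a common zero on $Z$, and hence on $X$.
\end{proof}

\subsection{Sizes of the parameters}

\begin{lemma}\label{lem:numbers}
Assume \eqref{eq:params} and put $\kappa=\log_2k$. Each of the numbers
\[
  9\ell(m+1)^\ell,\qquad 4(\ell+1)^{m-1},\qquad
  2\ell^3(2\kappa)^\ell,\qquad (2\ell)^{\ell}
\]
is at most $k$. Moreover $k\le d\le k^2$.
\end{lemma}

\begin{proof}
Since $\kappa\ge\ell^2$ and $\ell\ge\max(m,2^{10})$, each listed number is at most
$(2\kappa)^{\ell+2}$. We also have $\ell+2\le2\sqrt\kappa$, and
$2\log_2(2\kappa)\le\sqrt\kappa$ because $\kappa\ge2^{20}$. Therefore
$(2\kappa)^{\ell+2}\le2^\kappa=k$. Finally,
$k\le D\le d\le(\ell+1)\ell k+\ell\le2\ell^2k\le k^2$.
\end{proof}

\section{Making arbitrary forms obey the weights}\label{sec:lift}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
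Treat $\xi$ and $\nu$ as unknowns. For $r\in[R]$ and $\mu\in\cM$, let
$\phi_{r,\mu}(\xi,\nu)$ be the coefficient of $\mu$ in $\sigma(P_r)$. It is a
polynomial in $\xi$ and $\nu$.

\emph{Step 1: compute the twist.} Write $\mu=\prod_bz_b^{\gamma_b}$. A monomial of
$P_r$ contributes to $\phi_{r,\mu}$ only if it has degree $\gamma_b$ in
$u_{b,1},\dots,u_{b,W}$ for every $b$. Since $P_r$ is homogeneous, such a monomial
has degree $\delta_r-\sum_b\gamma_b$ in $x$. Hence $\phi_{r,\mu}$ has twist
\[
  \delta_r-\sum_b\gamma_b+\sum_b\gamma_b(1-\omega_b)=\delta_r-\wt\mu .
\]

\emph{Step 2: choose the point.} There are at most $R|\cM|<W$ pairs $(r,\mu)$ with
$\wt\mu\ne\delta_r$. By Lemma~\ref{lem:zeros}, the corresponding polynomials
$\phi_{r,\mu}$ vanish at a common point of $X$, and over $\CC$ this point can be
chosen within the stated bounds. Membership in $X$ is property~(i), and the
vanishing is property~(ii).
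\end{proof}

\section{From a homogeneous formula to a short skeleton}\label{sec:skeleton}

\begin{notebox}{Aim of this section}
Only the selector leaves are counted. Everything attached between two branch
points of the tree that they span is absorbed into two forms in $x$ and $u$. The
contraction must preserve the grading.
\end{notebox}

A \emph{skeleton} is a graded formula, with all weights equal to one, in which
each leaf is either a variable $y_{a,j}$ (a \emph{selector leaf}) or a form in
$\FF[x,u]$ (a \emph{coefficient leaf}).

\begin{lemma}[Contraction]\label{lem:skeleton}
Let $g$ be a nonzero form in the variables of $F$, with $\Lh(g)\le S$. There is an
index $i_0\in[W]$ with the following property. Let $g'$ be obtained from $g$ by
setting $y_{a,j,i_0}=y_{a,j}$ and $y_{a,j,i}=0$ for $i\ne i_0$. Then either $g'$
does not involve $y$, or it has a skeleton with $K\le S/W$ selector leaves and at
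most $4K$ coefficient leaves.
\end{lemma}

\begin{proof}
Take a graded formula for $g$ from Lemma~\ref{lem:graded}, and set to zero any
variables that are not variables of $F$. By averaging, there is an $i_0$ such that
the variables $y_{a,j,i_0}$, over all $a$ and $j$, label $K\le S/W$ leaves in
total. After the substitution we have a graded formula for $g'$ with $K$ selector
leaves. If $K=0$, then $g'$ does not involve $y$.

Let $v$ be a node with $K_v\ge1$ selector leaves in its subtree. We show by
induction that $v$ computes $\alpha\Psi+\beta$, where $\Psi$ is a skeleton with
$K_v$ selector leaves and at most $4K_v-4$ coefficient leaves, and where
$\alpha,\beta\in\FF[x,u]$ are forms with assigned degrees satisfying
\[
  \deg\alpha+\deg\Psi=\deg\beta=\deg v .
\]
If $v$ is a leaf, take $\Psi=v$, $\alpha=1$ and $\beta=0$.

Suppose that one child of $v$ has no selector leaves. It computes a form
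$\gamma\in\FF[x,u]$. Take $\Psi,\alpha,\beta$ from the other child. At a sum node
replace $(\alpha,\beta)$ by $(\alpha,\beta+\gamma)$, and at a product node replace
it by $(\gamma\alpha,\gamma\beta)$. Conditions (b) and (c) of
Definition~\ref{def:graded} give the required degrees.

Suppose that both children have selector leaves, $K_1$ and $K_2$ of them. Join
$\alpha_1\Psi_1+\beta_1$ and $\alpha_2\Psi_2+\beta_2$ by the operation at $v$. The
result is a skeleton $\Psi$ with at most $(4K_1-4)+(4K_2-4)+4=4K_v-4$ coefficient
leaves. Take $\alpha=1$ and $\beta=0$.

At the root, $\alpha\Psi+\beta$ is a skeleton with at most $4K-2$ coefficient
leaves.
\end{proof}

\section{Bounding the rank of a small homogeneous formula}\label{sec:rank}

\begin{notebox}{Aim of this section}
After the substitution, each coefficient leaf is cut at $z$-degree $m$. The lower
part obeys the weights, and it contains too few gadgets to spare the formula a
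long sequence of products. The upper part need not obey the weights, but all its
multiples have small rank.
\end{notebox}

\subsection{The part that obeys the weights}

\begin{lemma}[Few columns]\label{lem:columns}
Give $y_{a,j}$ weight $1$ and $z_{a,j}$ weight $w_j$. Suppose that $g\in\FF[y,z]$
has a graded formula with $N$ leaves, each labelled by a polynomial of $z$-degree
less than $m$. Then $M(g)$ has at most $N(m+1)^\ell k^{\ell-m}$ nonzero columns.
\end{lemma}

\begin{proof}
Define the \emph{level} of a node by $\lev v=\lfloor\deg v/(\ell+1)\rfloor$. For a
path from the root to a leaf, a \emph{side node} is a node off the path whose
parent is a product node on the path.

\emph{Step 1: follow a monomial to a leaf.} Suppose that $y_\bp z_\bj$ occurs in
$g$. Walk down from the root, carrying a divisor of this monomial that occurs at
the current node. At a sum node, move to a child at which the same monomial
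occurs. At a product node, the current monomial factors as $\mu'\mu''$, with
$\mu'$ occurring at one child and $\mu''$ at the other. Name them so that $\mu'$
has $z$-degree at least that of $\mu''$, and follow $\mu'$.

\emph{Step 2: read off subset sums.} The monomial $\mu''$ is left at a side node
$v$. Let $T\subseteq[\ell]$ be the set of $a$ for which $z_{a,j_a}$ divides
$\mu''$, and let $\eta$ be the $y$-degree of $\mu''$. Then $0\le\eta\le\ell$ and
$\deg v=(\ell+1)\sum_{a\in T}j_a+\eta$. Thus
\begin{equation}\label{eq:level}
  \lev v=\sum_{a\in T}j_a .
\end{equation}
In particular, $T$ is nonempty exactly when $v$ has positive level. The sets $T$
belonging to different side nodes are disjoint.

\emph{Step 3: there are at least $m$ such sums.} The carried monomial has
$z$-degree $\ell$ at the root and less than $m$ at the leaf. Its $z$-degree changes
only when we pass a side node of positive level, and then it keeps at least half
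of its value. If there are $c$ such side nodes, then
$\ell/2^c<m=\ell/2^{m-1}$. Hence $c\ge m$.

\emph{Step 4: count.} Fix the leaf at which the walk ends. This fixes the path, and
therefore the levels $b_1,\dots,b_m$ of its first $m$ side nodes of positive
level. By \eqref{eq:level}, there are disjoint nonempty sets
$T_1,\dots,T_m\subseteq[\ell]$ with $\sum_{a\in T_r}j_a=b_r$ for every $r$. There
are at most $(m+1)^\ell$ choices of these sets. For each choice, one coordinate
of $\bj$ in each $T_r$ is determined by the others, which leaves at most
$k^{\ell-m}$ vectors $\bj$. Summing over the $N$ leaves proves the lemma.
\end{proof}

\begin{checkbox}{cancellation is allowed}
The walk uses only that a monomial of a sum occurs in some summand, and that a
monomial of a product is a product of monomials of the factors. Nodes may contain
any other monomials, including non-multilinear ones that cancel later.
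\end{checkbox}

\subsection{The remainder}

\begin{lemma}[Multiples of a high-order polynomial]\label{lem:tail}
Suppose that every monomial of $P\in\FF[z]$ has $z$-degree at least $m$. Then
$\rank M(PQ)\le2^\ell k^{\ell-m}$ for every $Q\in\FF[y,z]$.
\end{lemma}

\begin{proof}
For $T\subseteq[\ell]$ write $z_{\bj,T}=\prod_{a\in T}z_{a,j_a}$, and let $[\mu]Q$
denote the coefficient of $\mu$ in $Q$. Then
\[
  M(PQ)_{\bp,\bj}=\sum_{|T|\ge m}
  \big([z_{\bj,T}]P\big)\,\big([y_\bp\, z_{\bj,[\ell]\smallsetminus T}]Q\big).
\]
Consider the summand for a fixed $T$ as a matrix. Its column $\bj$ is a scalar
multiple of a vector that depends only on the coordinates of $\bj$ outside $T$.
So its rank is at most $k^{\ell-|T|}\le k^{\ell-m}$. There are at most $2^\ell$
summands.
\end{proof}

\subsection{The formula-side count}

\begin{proposition}\label{prop:formula}
Let $\FF$ be algebraically closed, and let $g$ be a nonzero form in the variables
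of $F$ with $\Lh(g)<k^{3m-4}$. Then there is an admissible substitution $\tau$ such
that
\[
  \rank M(\tau g)<k^{\ell-1}/\ell .
\]
If $\FF=\CC$, then $\tau$ can be taken to be bounded.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:skeleton} to obtain $i_0$ and $g'$. If $g'$ does not involve
$y$, take $\xi$ and every vector $\nu_{a,j}$ to be $(1,0,\dots,0)$. Then
$M(\tau g)=0$. Otherwise $g'$ has a skeleton with
\[
  K<k^{3m-4}/W=k^{m-2}
\]
selector leaves and $R\le4K$ coefficient leaves. Let $P_1,\dots,P_R$ be the labels
of the coefficient leaves, and let $\delta_1,\dots,\delta_R$ be their assigned
degrees.

Let $\cM$ consist of all monomials of $z$-degree less than $m$ in the $\ell k$
variables $z_{a,j}$. Then $|\cM|\le(\ell k+1)^{m-1}$, so Lemma~\ref{lem:numbers}
gives
\[
  R\,|\cM|\le4(\ell+1)^{m-1}k^{m-1}K\le k^mK<k^{2m-2}=W .
\]
Apply Theorem~\ref{thm:lift}, with $b$ ranging over the pairs $(a,j)$ and with
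$\omega_{(a,j)}=w_j$. The resulting $\sigma$, together with $i_0$, is an admissible
substitution $\tau$. Over $\CC$ it is bounded.

Write $\sigma(P_r)=P_r^\lo+P_r^\hi$, where $P_r^\lo$ collects the monomials in
$\cM$. By Theorem~\ref{thm:lift}(ii), $P_r^\lo$ is weighted homogeneous of weight
$\delta_r$. Replace each label $P_r$ in the skeleton by $P_r^\lo$, and keep all
assigned degrees. The result is a graded formula for the weights of
Lemma~\ref{lem:columns}. It has at most $5K$ leaves, all of $z$-degree less than
$m$. Let $g^\lo$ be its output.

The same tree with the labels $\sigma(P_r)$ computes $\tau g$. The two labellings
agree modulo the ideal $(P_1^\hi,\dots,P_R^\hi)$, so the two outputs agree modulo
that ideal:
\[
  \tau g=g^\lo+\sum_{r=1}^RP_r^\hi Q_r\qquad\text{for some }Q_r\in\FF[y,z].
\]
The map $M$ is linear and rank is subadditive. Lemmas~\ref{lem:columns},
\ref{lem:tail} and~\ref{lem:numbers} therefore give
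\[
  \rank M(\tau g)\le5K(m+1)^\ell k^{\ell-m}+4K\,2^\ell k^{\ell-m}
  <9(m+1)^\ell k^{\ell-2}\le\frac{k^{\ell-1}}{\ell}. \qedhere
\]
\end{proof}

\section{Why the target has large rank and a small formula}\label{sec:target}

\begin{proposition}[The target-side count]\label{prop:target}
For every admissible substitution $\tau$, we have
$\rank M(\tau F)=|\cJ|\ge k^{\ell-1}/\ell$.
\end{proposition}

\begin{proof}
By Definition~\ref{def:admissible}, $\tau(Y_{a,j})=y_{a,j}$ and
$\tau(U_{a,j})=z_{a,j}$. Hence $\tau F=\sum_{\bj\in\cJ}y_\bj z_\bj$, and
$M(\tau F)$ is diagonal with exactly $|\cJ|$ nonzero entries.

The number $|\cJ|$ is the coefficient of $t^D$ in the integer polynomial
$(t+\dots+t^k)^\ell$. A product of polynomials with nonnegative, symmetric,
unimodal coefficient sequences again has such a sequence
\cite[Proposition~1]{Sta89}. Here the centre of symmetry is $D$, which is an
integer because $\ell$ is even. So $|\cJ|$ is the largest of at most $\ell k$
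nonzero coefficients whose sum is $k^\ell$.
\end{proof}

\begin{proposition}[Upper bounds]\label{prop:upper}
Over every field, $F$ has a formula of size at most $k^{2m+2}$, of constant depth
when unbounded fan-in is allowed. Also, $\Lh(F)\le k^{3m+\log_2m}$.
\end{proposition}

\begin{proof}
Written as defined, $Y_{a,j}U_{a,j}$ is a homogeneous formula of size $W(1+w_j)$.

\emph{General formulas.} We use interpolation, as in Ben-Or's construction. Put
\[
  \Lambda_a(t)=\sum_{j=1}^kt^jY_{a,j}U_{a,j}.
\]
Then $F$ is the coefficient of $t^D$ in $\prod_a\Lambda_a(t)$, which has degree at
most $\ell k$ in $t$. Choose an extension $\mathbb E$ of $\FF$ with at least
$\ell k+1$ elements and of degree $e\le2\kappa$, where $\kappa=\log_2k$. One can
take $e=1$ if $\FF$ is large enough, and $e=\lceil\log_2(\ell k+1)\rceil$
otherwise. Lagrange interpolation at $\ell k+1$ points $t\in\mathbb E$ gives
constants $c_t\in\mathbb E$ with
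\[
  F=\sum_tc_t\prod_{a=1}^\ell\Lambda_a(t).
\]
Let $\theta_1,\dots,\theta_e$ be a basis of $\mathbb E$ over $\FF$, and write
$\Lambda_a(t)=\sum_r\theta_r\Lambda_{a,t,r}$. Each $\Lambda_{a,t,r}$ is an
$\FF$-linear combination of the $k$ products $Y_{a,j}U_{a,j}$. Apply to all
coefficients an $\FF$-linear map $\varphi:\mathbb E\to\FF$ with $\varphi(1)=1$. We
obtain
\[
  F=\sum_t\ \sum_{r_1,\dots,r_\ell\in[e]}
  \varphi(c_t\theta_{r_1}\cdots\theta_{r_\ell})\prod_{a=1}^\ell\Lambda_{a,t,r_a}.
\]
This is a formula over $\FF$ with six layers of unbounded fan-in. By
Lemma~\ref{lem:numbers}, its size is at most
\[
  (\ell k+1)\,e^\ell\cdot\ell k\cdot W\big(1+(\ell+1)k\big)
  \le2\ell^3e^\ell k^3W\le k^4W=k^{2m+2}.
\]

\emph{Homogeneous formulas.} For an interval $I\subseteq[\ell]$, let $F_{I,b}$ be
the coefficient of $t^b$ in $\prod_{a\in I}\Lambda_a(t)$. It is a form of degree
$(\ell+1)b+|I|$. If $|I|=1$, it has a homogeneous formula of size at most
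$2\ell kW$. Otherwise split $I$ into two intervals $I_1,I_2$ whose lengths differ
by at most one, and use
\[
  F_{I,b}=\sum_{b'}F_{I_1,b'}F_{I_2,b-b'} .
\]
This sum has at most $\ell k$ nonzero terms, all of the same degree. The recursion
has depth $\Delta=\lceil\log_2\ell\rceil\le m+\log_2m$. Hence
$\Lh(F)\le(2\ell k)^{\Delta+1}W$. Since $\Delta+1\le\ell$,
Lemma~\ref{lem:numbers} bounds this by $k^{\Delta+2}W\le k^{3m+\log_2m}$.
\end{proof}

\section{Combining the two rank counts}\label{sec:combine}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bounds are Proposition~\ref{prop:upper}. The polynomial $F$ depends on
each of $x_1,\dots,x_W$, so $L(F)\ge W=k^{2m-2}$.

A homogeneous formula over $\FF$ is also one over the algebraic closure of $\FF$.
For the remaining bound we may therefore assume that $\FF$ is algebraically
closed. If $\Lh(F)<k^{3m-4}$, then Proposition~\ref{prop:formula} gives an
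admissible $\tau$ with $\rank M(\tau F)<k^{\ell-1}/\ell$. This contradicts
Proposition~\ref{prop:target}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:border}]
Suppose that $g_1,g_2,\dots$ are forms of degree $d$ converging to $F$, with
$\Lh(g_n)<k^{3m-4}$ for all $n$. We may set any additional variables to zero and
assume that every $g_n$ is nonzero. Proposition~\ref{prop:formula} gives bounded
admissible substitutions $\tau_n$ with
\[
  \rank M(\tau_ng_n)<k^{\ell-1}/\ell\le|\cJ| .
\]
By compactness, after passing to a subsequence, the index $i_0$ is constant and
$\tau_n$ converges to an admissible substitution $\tau$. The entries of
$M(\tau_ng_n)$ are fixed polynomials in the coefficients of $g_n$ and the scalars
of $\tau_n$. Thus $M(\tau_ng_n)\to M(\tau F)$. All minors of order $|\cJ|$ vanish
along the sequence, so they vanish for $M(\tau F)$. This contradicts
Proposition~\ref{prop:target}.
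\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cost}]
(i) We may assume $\varepsilon<1$. Choose $m\ge8$ with $\varepsilon(2m+2)\ge2c+8$,
and choose $k>c$ satisfying \eqref{eq:params}. Since $d\le k^2$,
\[
  c\,d^{\,c}L(F)^{3/2-\varepsilon}
  \le c\,k^{2c+3m+3-\varepsilon(2m+2)}\le c\,k^{3m-5}<k^{3m-4}\le\Lh(F).
\]

(ii) For $k=2^{\ell^2}$, both $\log\log s$ and $\log\log d$ are $\Theta(m)$. We have
$d\le k^2=s^{1/(m+1)}$ and
\[
  \Lh(F)\ge k^{3m-4}=s^{\frac32-\frac7{2m+2}},\qquad
  \frac{\Lh(F)}{L(F)}\ge k^{m-6}\ge d^{(m-6)/2}.
\]
Over $\CC$, Theorem~\ref{thm:border} gives the same estimates for $\Lhb$.
\end{proof}

\section{What the argument needs, and what it leaves open}\label{sec:scope}

\begin{enumerate}[leftmargin=2em]
\item \emph{Homogeneity is the only restriction.} The formula may have any depth,
any individual degrees and any constants. Homogeneity gives each coefficient in
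Theorem~\ref{thm:lift} a single twist, and it gives each side node in
Lemma~\ref{lem:columns} a single level.

\item \emph{The characteristic is irrelevant.} The twists are integers and the Chow
ring has integer coefficients. A twist divisible by the characteristic is still
nonzero there.

\item \emph{The size convention is harmless.} The lower bounds count only variable
leaves. In the formulas of Proposition~\ref{prop:upper}, the total number of
nodes is within a constant factor of the stated bounds.

\item \emph{The substitution depends on the formula.} This causes no difficulty,
because $\tau F$ is the same for every admissible $\tau$. In the border model the
coefficients inside the formulas may diverge, but the substitutions stay in a
compact set.

\item \emph{No superpolynomial separation is claimed.} The overhead is
superpolynomial in the degree and polynomial in the size.
Lemma~\ref{lem:zeros} requires fewer equations than variables, so our argument
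says nothing once the skeleton has $W$ coefficient leaves.
\end{enumerate}

\paragraph{Open questions.}
(1)~Can $\Lh(f)$ be superpolynomial in $L(f)$?
(2)~Can the exponent $3/2$ be raised to $2$? The loss comes from imposing about
$k^{m-1}$ conditions on each coefficient leaf.
(3)~Is a factor $d^{\Omega(1)}$ necessary when homogenizing single-output circuits
or algebraic branching programs?

\appendix

\section{External inputs and where they enter}

\begin{center}\small
\begin{tabularx}{\textwidth}{@{}XlX@{}}
\toprule
Input & Location & Role\\
\midrule
Projective bundle theorem and excision, \ref{f:proj} and \ref{f:exc}
& Lemma~\ref{lem:zeros} & Show that $h^E$ stays nonzero on $Z$\\
Whitney formula, \ref{f:whit}
& Lemma~\ref{lem:zeros} & Turns a nonzero top Chern class into a common zero\\
Products of symmetric unimodal polynomials
& Proposition~\ref{prop:target} & Shows that the central value $D$ makes $\cJ$ large\\
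\bottomrule
\end{tabularx}
\end{center}

No earlier complexity lower bound is used as a black box.

\end{document}
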